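\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}
\newtheorem{theo}[prop]{Theorem}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lemm}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{rema}[prop]{Remark}
\newtheorem{exam}[prop]{Example}

\newcommand{\bA}{\mathbb A}
\newcommand{\bC}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fX}{\mathfrak X}
\newcommand{\fo}{\mathfrak o}
\newcommand{\Spec}{\operatorname{Spec}}

\title[Strong approximation with no place omitted]{Strong approximation
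with no place omitted for rationally connected varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study smooth, possibly non-proper, rationally connected varieties over
the function field of a curve. We show that the fundamental group gives the
only obstruction to strong approximation at all places simultaneously.
This holds without restriction in characteristic zero, and under a tameness
condition in positive characteristic. It yields sections with prescribed
jets for open fibrations, with no hypothesis on rational curves in the
special fibers.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Sections of a non-proper fibration over a curve are the geometric
counterpart of integral points. Approximation theorems for them usually
leave one place free, where the section may run into the boundary. When the
fibers contain enough complete rational curves, one can ask to control
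every place. An obstruction then appears, coming from \'etale covers of the
generic fiber. We show that there is no other.

Fix an algebraically closed field $k$ of characteristic $p\ge0$ and a smooth
projective connected curve $B$ over $k$. Write $F=k(B)$, and $\bA_F$ for the
full ring of adeles. Varieties are geometrically integral and
quasi-projective. A variety $U$ is \emph{separably rationally connected}
(SRC) if it is smooth and, over the algebraic closure, there is a very free
curve $f:\bP^1\to U$, i.e., one with $f^*T_U$ ample. The geometric \'etale
fundamental group of $U$ is then finite, but it need not be trivial. A
\emph{universal cover} is a finite \'etale morphism of varieties $U'\to U$,
defined over the ground field, with $U'$ geometrically simply connected.

\begin{theo}\label{theo:main}
Let $U$ be an SRC variety over $F$. If $p>0$, assume that $U$ is tame. Then
the closure of $U(F)$ in $U(\bA_F)$ consists exactly of the adelic points
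that lift to a universal cover of $U$. In particular, if $U$ is
geometrically simply connected, then $U(F)$ is dense in $U(\bA_F)$.
\end{theo}

Tameness (Definition~\ref{defi:tame}) is a condition on the boundary of $U$.
It holds in every characteristic if $U$ has complement of codimension at
least two in a smooth projective variety or a tame orbifold. It holds for
every SRC variety $U\subset\bP^N_F$ once $p$ exceeds a bound depending only
on $N$ and the degrees of the defining equations and inequations. This bound
does not involve $B$, the coefficients, or the adelic point.

A smooth fibration \emph{satisfies approximation} if any finite collection
of jets of local sections, at distinct points of the base, comes from a
global section.

\begin{coro}\label{coro:fib}
Let $S\subset B$ be finite, possibly empty. Let $\cY\to B\setminus S$ be a
smooth surjective separated morphism of algebraic spaces of finite type,
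whose generic fiber $U$ is as in Theorem~\ref{theo:main}. Then $\cY$ has
sections and satisfies approximation in each of the following cases:
\begin{enumerate}
\item $U$ is geometrically simply connected;
\item the fibers are connected and there is at least one section;
\item $p=0$ and $S\neq\emptyset$.
\end{enumerate}
\end{coro}

Hassett and Tschinkel \cite[Theorems 1 and 15]{HT2} reach this conclusion
assuming both that a section exists and that \emph{every} fiber is strongly
rationally connected. Case (2) weakens the second assumption to
connectedness, and cases (1) and (3) remove both. In characteristic zero
quasi-projectivity can be dropped (Remark~\ref{rema:chow}), so their
Theorem~1 is contained in case (2). For constant varieties over $\bC(t)$,
our hypotheses for density are also necessary.

\begin{coro}\label{coro:iff}
Let $U$ be a smooth complex variety of positive dimension, and $F=\bC(t)$.
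Then $U(F)$ is dense in $U(\bA_F)$ if and only if $U$ contains a very free
curve and has trivial \'etale fundamental group.
\end{coro}

For projective $U$, Theorem~\ref{theo:main} is the weak approximation
conjecture of \cite{HT1}, and we claim no priority for that case. After
partial results such as \cite{HT1,HT2,Ti,TZ}, it became accessible over $\bC$
in 2026 through analytic methods; see \cite[Remark 2.3]{CaT}, and
\cite{DGX,Wu} for analytic work in this direction. Starr and Tian have
announced a proof in all characteristics, as reported in \cite{CaT,XX}.
Their manuscript is unpublished, so we include a proof
(Theorem~\ref{theo:WA}).

For open varieties, the closest result we know is that of J.~Xu and Z.~Xu
\cite{XX}. It treats integral jets in a product $U\times\bP^1\to\bP^1$, where
no obstruction arises. The theorems of Chen--Zhu \cite{CZ} and
Colliot-Th\'el\`ene \cite{CT} concern special classes of varieties and leave a
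place free. Obstructions from \'etale covers over $F$ go back to \cite{CG}.
By \cite{Xu} (see \cite[Corollary 1.2]{XX}), Theorem~\ref{theo:main} applies
to the smooth locus of every klt Fano variety in characteristic zero.

We have not been able to decide whether Theorem~\ref{theo:main} holds without
tameness in small characteristic. Corollary~\ref{coro:fib}(2) does not: there
are counterexamples for every $p>0$ (Example~\ref{exam:wild}).

The proof begins with a rational point that is correct at the prescribed
places but meets the boundary elsewhere. We regard it as an orbifold curve
in a compactification of $U$ and remove its stacky points one at a time. The
main step, Theorem~\ref{theo:bound}, shows that simple connectivity makes
this possible. It compares two degenerations of a cyclic cover of an
elliptic curve, a device used by Tian and Xu \cite{TX} for cohomology classes
on projective varieties. Complete rational curves in $U$ then remove the
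remaining intersections with the boundary.

\section{Adelic points and \'etale covers}

For $b\in B$ with local parameter $z$, put $\fo_b=k[[z]]$ and $F_b=k((z))$.
Let $D\subset B$ be finite and let $\cY\to B\setminus D$ be a smooth
quasi-projective model of $U$. As $D$ varies, the sets
$$\prod_{b\in D}\Omega_b\times\prod_{b\notin D}\cY(\fo_b),
\qquad \Omega_b\subset U(F_b)\text{ open},$$
form a basis for the topology of $U(\bA_F)$. We call
$(x_b)\in\prod_{b\in D}U(F_b)$ \emph{attainable} in $\cY$ if it lies in the
closure of $\cY(B\setminus D)$.

\begin{rema}\label{rema:const}
Fix an affine chart containing $x_b$. For a field $K\supset k$, call a point
of $U(K((z)))$ \emph{$N$-close} to $x_b$ if it lies in the chart and its
coordinates agree with those of $x_b$ modulo $z^N$. Suppose that a fibration
over a curve and finitely many such conditions are defined over $K_0$. If a
section satisfies them over some extension of $K_0$, then one does over a
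finite extension. Indeed, spread the section out over a finitely generated
$K_0$-algebra, invert the leading coefficients of the denominators, and pass
to a closed point. We refer to this as \emph{specializing constants}.
\end{rema}

An \emph{orbifold} is a smooth proper geometrically connected
Deligne--Mumford stack with projective coarse space, trivial generic
stabilizer, and stabilizers of order invertible in the ground field.

\begin{defi}\label{defi:tame}
An SRC variety $U$ over a field is \emph{tame} if there exist
\begin{itemize}
\item an orbifold $\fX$ containing $U$ as a dense open subset;
\item an \'etale morphism $O\to\fX$ from a scheme of finite type, whose image
has complement of codimension at least two;
\item a morphism $g:\bP^1\times O_U\to U$, where $O_U=O\times_{\fX}U$, such
that $g(0,\cdot)$ is the projection and $g(\infty,\cdot)$ extends to a
morphism $O\to U$.
\end{itemize}
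\end{defi}

If $\fX\setminus U$ has codimension at least two, take $O=U$ and let $g$ be
the projection.

\begin{prop}\label{prop:tame}
In characteristic zero every SRC variety is tame. Given a smooth family of
varieties over a scheme $Z$ of finite type over $\bZ$, there is a $p_0$ such
that every SRC member over a field of characteristic $>p_0$ is tame.
\end{prop}

\begin{proof}
Let $U$ be SRC over a field $K$ of characteristic zero, and let $X$ be a
smooth projective compactification with simple normal crossing boundary
$\sum\Delta_i$. The very free curves through a suitable closed point $x$
dominate $U$. Hence there are a finite extension $L/K(U)$ and a morphism
$g:\bP^1_L\to U$ sending $0$ to the generic point and $\infty$ to $x$.

In the normalization of $X$ in $L$, choose a prime divisor over each
$\Delta_i$, with ramification index $m_i$. Let $\fX$ be the root stack of $X$
of order $m_i$ along $\Delta_i$. A small neighborhood $O_i$ of the generic
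point of the chosen divisor is \'etale over $\fX$, and $g$ is defined on
$\bP^1\times(O_i)_U$. The map $g(\infty,\cdot)$ factors through $x$, so it
extends to $O_i$ by normality. Take $O=U\sqcup\coprod O_i$.

For the second assertion, replace $Z$ by the open set of SRC members and use
Noetherian induction. We may assume $Z$ integral. If its function field has
positive characteristic, take $p_0$ larger than that. Otherwise the data
just constructed spread out over a dense open subset.
\end{proof}

\begin{lemm}\label{lemm:cover}
Let $U$ be tame over a field $K$.
\begin{enumerate}
\item $U$ is birational to a smooth projective SRC variety. If $K=F$, then
$U(F_b)\ne\emptyset$ for all $b$.
\item Every universal cover of $U$ is tame.
\item If $K$ is algebraically closed, each subgroup of prime order of
$\pi_1(U)$ is the monodromy group of a point of $U(K((z)))$, and
$|\pi_1(U)|$ is invertible in $K$.
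\end{enumerate}
\end{lemm}

\begin{proof}
(1) After blow-ups and root constructions along smooth centers, an orbifold
has smooth coarse space \cite{Be,BR}. This space is SRC by
\cite[IV.3.7]{Ko1}. Over $F$ it has a rational point \cite{GHS,dJS}, so its
$F_b$-points are Zariski dense.

(2) Let $U'\to U$ be a universal cover. Very free curves lift to $U'$. A
finite \'etale cover of $\bP^1\times O_U$ is pulled back from $O_U$. So the
pullbacks of $U'$ by $g(0,\cdot)$ and $g(\infty,\cdot)$ are isomorphic, and
they extend to an \'etale cover of $O$. By purity, $U'$ extends to a finite
\'etale cover $\fX'\to\fX$. Put $O'=O\times_{\fX}\fX'$. The morphism $g$ lifts
to $\bP^1\times O'_{U'}\to U'$. Its value at $\infty$ extends to $O'$ because
$O'$ is normal and $U'\to U$ is finite.

(3) Given such a subgroup $H$, twist the universal cover by an $H$-torsor
over $K(z)$ that is totally ramified at $z=0$. By (1) and (2) the twist has a
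$K((z))$-point, whose image in $U$ has monodromy $H$. On the other hand, any
$K((z))$-point of $\fX$ extends to $K[[z^{1/n}]]$ for some $n$ invertible in
$K$, and the universal cover is \'etale over $\fX$. Hence $|H|$ divides $n$.
\end{proof}

\begin{lemm}\label{lemm:easy}
An adelic point $(x_b)$ in the closure of $U(F)$ lifts to a universal cover.
\end{lemm}

\begin{proof}
A rational point determines a universal cover $U'\to U$, which is a torsor
under a finite \'etale $F$-group. Spread it out over a model $\cY$ on
$B\setminus D$, with $x_b\in\cY(\fo_b)$ for $b\notin D$. Choose
$x\in\cY(B\setminus D)$ close to $x_b$ for $b\in D$. The fibers of $U'$ over
$x$ and $x_b$ are isomorphic $F_b$-torsors for every $b$; outside $D$ both
are trivial. So $(x_b)$ lifts to the twist of $U'$ by its fiber over $x$.
\end{proof}

\section{Orbifolds, combs, and smoothings}

Apart from moduli stacks, all stacks below are separated, of finite type,
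tame, and Deligne--Mumford. An \emph{orbicurve} is a one-dimensional orbifold
over $k$. A \emph{twisted curve} is a nodal curve with stack structure only
at its markings and nodes. The nodes have the form $[\{uv=0\}/\mu_n]$, with
$\zeta$ acting by $(\zeta u,\zeta^{-1}v)$.

We use that Hom stacks are algebraic \cite{Ol}, and that maps can be glued
along nodes \cite[Appendix A]{AGV}. We also use that twisted stable maps of
fixed genus, degree and number of markings into a family of orbifolds form a
proper stack over the base \cite[Theorem 1.4.1]{AV}.

\begin{theo}[{\cite[Corollary 1.3]{XX}}]\label{theo:XX}
Let $V$ be an SRC variety over $k$ and $m\ge1$. Every morphism from a
nonempty finite subscheme of $\bP^1$ to $V$ extends to $f:\bP^1\to V$ such
that all summands of $f^*T_V$ have degree at least $m$.
\end{theo}

Call a smooth stack over $k$ \emph{flexible} if it has dimension at least two
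and receives a smooth surjection from an SRC variety $V$. It then contains
an unramified very free curve through any point in any direction. To see
this, apply Theorem~\ref{theo:XX} on $V$ with $m=3$, and take a general
deformation preserving the given $1$-jet.

An orbifold $\fX$ of dimension at least two with a dense open SRC subvariety
$U$ is flexible. Its stabilizers act faithfully on tangent spaces, so the
locus $V$ of points with trivial stabilizer in $\bP(\cO\oplus T_{\fX})$
surjects onto $\fX$. This $V$ is quasi-projective. It is SRC because it
contains a projective bundle over $U$.

The next lemma is the comb construction of \cite{GHS}.

\begin{lemm}\label{lemm:comb}
Let $\cC$ be an orbicurve and $\cZ\to\cC$ a smooth morphism with flexible
general fiber and relative tangent bundle $T$. For each section $s$ and
effective divisor $E$, there is a section $s'$ with
$$s'|_E\simeq s|_E,\qquad H^1(\cC,s'^*T(-E))=0.$$
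\end{lemm}

\begin{proof}
Enlarge $E$ so that it contains each stacky point at least twice. Choose
distinct general points $c_i$ and nonzero vectors $v_i\in(s^*T)_{c_i}$. Let
$\cN'$ be the sheaf of sections of $s^*T$ with at most simple poles at the
$c_i$, in the directions $v_i$. The dual of $H^1(\cN'(-E))$ consists of the
sections of $s^*T^\vee\otimes\omega_{\cC}(E)$ that annihilate every $v_i$. So
we can arrange that this group vanishes, even after omitting any one $c_i$.

At $s(c_i)$ attach a vertical unramified very free curve with direction
$v_i$. The resulting comb is unramified over $\cZ$; let $\cN$ be its normal
bundle. By \cite[Lemma 2.6]{GHS}, which is \'etale local, $\cN|_{\cC}=\cN'$,
and a section of $\cN$ smooths the node $c_i$ exactly when it has a pole
there. On each tooth $H^1(\cN(-1))=0$. Hence $H^1(\cN(-E))=0$, and each node
is smoothed by some section of $\cN(-E)$.

The comb therefore has a smoothing that is fixed along $E$. This has degree
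one over $\cC$ and is \'etale at the stacky points, so it is a section. The
vanishing persists by semicontinuity.
\end{proof}

A \emph{type} in a stack $\fX$ is a representable morphism
$\xi:B\mu_n\to\fX$, that is, a point $x$ with an injection
$\mu_n\to\operatorname{Aut}(x)$. Composition with inversion gives $\xi^{-1}$.
For smooth $\fX$ the types form a smooth stack $I(\fX)$, the cyclotomic
inertia stack \cite[Section 3]{AGV}. A representable map from an orbicurve
has a type at each point, the stabilizer being identified with $\mu_n$ by
its action on the tangent line.

\begin{defi}
Let $\bP^1[n]$ be the root stack of $\bP^1$ of order $n$ at $0$. A type
\emph{bounds} if it is the type at $0$ of a map $\bP^1[n]\to\fX$.
\end{defi}

\begin{lemm}\label{lemm:glue}
Let $\cZ\to\cC$ be as in Lemma~\ref{lemm:comb}. Let $c\in\cC$ be an ordinary
point with $\cZ_c$ flexible, and $\cC'$ the root stack of order $n$ at $c$.
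Let $s:\cC'\to\cZ$ be a $\cC$-morphism of type $\xi$ at $c$, and suppose that
$\xi^{-1}$ bounds in $\cZ_c$. Then for each effective divisor $E$ disjoint
from $c$, some section $\cC\to\cZ$ agrees with $s$ on $E$.
\end{lemm}

\begin{proof}
Let $r:\bP^1[n]\to\cZ_c$ have type $\xi^{-1}$. By Lemma~\ref{lemm:comb} we may
assume that $H^1(s^*T(-E))=0$ and $H^1(r^*T(-0))=0$, without changing $s|_E$
or the two types.

Let $z$ be a local parameter at $c$. Take the stack-theoretic weighted
blow-up of $\cC\times\bA^1_t$ at $(c,0)$, with weights $n$ on $z$ and $1$ on
$t$. Its new stacky point has the chart $[\{(u,v)\}/\mu_n]$ with $z=u^n$,
$t=uv$. Thus the fiber over $t=0$ is the twisted curve $\cC'\cup\bP^1[n]$,
and the other fibers are $\cC$. The maps $s$ and $r$ glue to a
$\cC$-morphism $f$ on the special fiber, and $H^1(f^*T(-E))=0$. So $f$ deforms
to nearby fibers with $f|_E$ fixed.
\end{proof}

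\begin{lemm}\label{lemm:tree}
Let $\fX$ be a flexible orbifold.
\begin{enumerate}
\item Consider a representable map to $\fX$ from a twisted curve of genus
zero, with markings of types $\xi,\eta_1,\dots,\eta_r$. If every
$\eta_i^{-1}$ bounds, then $\xi$ bounds.
\item The types that bound form a union of components of $I(\fX)$.
\end{enumerate}
\end{lemm}

\begin{proof}
(1) Use induction on the number of components. Let $\cC$ be the component
carrying $\xi$. If a node has type $\eta$ on $\cC$, it has type $\eta^{-1}$
on the subtree attached there, so $\eta^{-1}$ bounds by induction. Now
Lemma~\ref{lemm:glue} removes every stacky point of $\cC$ other than the
first marking.

(2) Suppose that $\xi$ bounds. By Lemma~\ref{lemm:comb} with $E$ large, it is
the type of a map $r:\bP^1[n]\to\fX$ of positive degree with
$H^1(r^*T(-0))=0$. Deformations of $r$ realize an open neighborhood of $\xi$
in $I(\fX)$. By properness, every type in the same component occurs at the
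marking of a one-pointed twisted stable map of genus zero. Apply (1).
\end{proof}

\section{Local deformations of sections}

Our next tool globalizes deformations of a section that are given near
finitely many points and may have indeterminacies there. A construction with
this purpose appears in \cite{XX}, and the announced work of Starr and Tian
also rests on a local--global principle for deformations.

Put $R=k[[t]]$ and $K=k((t))$. Let $\Gamma$ be the local ring of $B_R$ at the
generic point of the closed fiber; its residue field is $F$. For $b\in B$,
let $R_b$ be the local ring of $B_R$ at $b$ and $A_b=k[[t,z]]$ its
completion. Put $\Gamma_b=(A_b)_{(t)}$, with residue field $F_b$.

By Weierstrass preparation, every element of $A_b$ prime to $t$ is a unit
times an element of $R_b$. If $h\in R_b$ is a non-unit prime to $t$, then
$A_b$ is the $h$-adic completion of $R_b$. Consequently $\Gamma_b$ embeds in
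the completion $K(B)_w$ at each closed point $w\in B_K$ specializing to $b$.
We write $a_w$ for the image of a $\Gamma_b$-point $a_b$. Among these $w$ is
the constant point $b_K$, with completion $K((z))$.

\begin{prop}\label{prop:local}
Let $\cW\to B_R$ be smooth and quasi-projective, not necessarily surjective,
with $\cW_F$ an SRC variety of dimension at least two. Let $D\subset B$ be
finite and $a_b\in\cW(\Gamma_b)$ for $b\in D$. Assume that
$(a_b\bmod t)_{b\in D}$ is attainable in $\cW|_{t=0}$. Then there is a finite
set $\Sigma\supset D_K$ of closed points of $B_K$, all specializing into $D$,
such that $(a_w)_{w\in\Sigma}$ lies in the closure of
$\cW(B_K\setminus\Sigma)$.
\end{prop}

\begin{proof}
Fix $b\in D$. The point $a=a_b$ lies in an affine open subset of $\cW_\Gamma$
given by equations $P_1(x)=\dots=P_c(x)=0$, with an invertible $c\times c$
Jacobian minor. Choose $h\in zR_b$ prime to $t$, such that this chart is
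defined over $R_b[1/h]$ and $a$ is an $A_b[1/h]$-point of it. Let
$\Delta\subset B_R$ be the divisor meeting the closed fiber in $D$ with these
local equations $h$, and let $\Sigma$ be the support of $\Delta_K$.

Choose an invertible matrix $J$ over $A_b[1/h]$ with $dP(a)J=(I\ \ 0)$. For
$M\gg0$, Taylor's formula gives
\begin{equation}\label{eq:chart}
h^{-M}P_i(a+h^MJu)\equiv u_i\pmod{hA_b[u]},\qquad 1\le i\le c.
\end{equation}
Replace $a$ and $J$ by $h$-adically close $a'$ and $J'$ with entries in
$R_b[1/h]$. Then \eqref{eq:chart} still holds, $J'$ is invertible, and
$a=a'+h^MJ'u$ for a vector $u$ with entries in $A_b$. The left sides of
\eqref{eq:chart} now lie in $R_b[u]$. They define a smooth $R_b$-scheme that
equals our chart where $h\ne0$.

Spread these schemes out over small neighborhoods of the points $b$, and glue
them to $\cW|_{B_R\setminus\Delta}$. We obtain a smooth morphism
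$\cZ\to B_R$. It is separated, since each new chart is glued along the whole
of its part over $h\neq0$.

A section over $B\setminus D$ that is close enough to $(a_b\bmod t)$ has
integral coordinates $u$, so it extends to a section $s$ of $\cZ|_{t=0}$. By
Lemma~\ref{lemm:comb} we may assume $H^1(B,s^*T)=0$. Then $s$ lifts modulo all
powers of $t$, and the lift is algebraic by Grothendieck's existence theorem.
Near $b$, its coordinates $x$ agree with $a$ modulo $h^{M-e}$, with $e$
independent of $M$. Let $M$ grow.
\end{proof}

For projective varieties, the following consequence is due to Roth and Starr
\cite{RS}.

\begin{coro}\label{coro:R}
Let $\cY\to B\setminus D$ be a smooth quasi-projective model of an SRC variety
$U$ of dimension at least two. Let $g_b:\bP^1_{F_b}\to U$ be morphisms, for
$b\in D$. If $(g_b(0))$ is attainable in $\cY$, then so is $(g_b(\infty))$.
\end{coro}

\begin{proof}
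Apply Proposition~\ref{prop:local} to $\cY_R$ and
$$a_b=g_b(t/z^m)\in U(A_b[1/z]).$$
At $w=b_K$, the point $a_w$ is $N$-close to $g_b(\infty)$ once $m$ is large.
At every other $w$ it is integral, which is an open condition. We get a
section over $(B\setminus D)_K$ that is $N$-close to each $g_b(\infty)$.
Specialize constants.
\end{proof}

\begin{theo}[cf.\ the Introduction]\label{theo:WA}
Let $X$ be a smooth projective SRC variety over $F$. Then $X(F)$ is dense in
$\prod_{b\in D}X(F_b)$ for every finite $D\subset B$.
\end{theo}

\begin{proof}
As in \cite{GHS,dJS}, we deform a multisection until a section splits off.
Multiplying by $\bP^2$, assume $\dim X\ge2$. Since $X(F)\ne\emptyset$, we may
enlarge $D$ so that it is nonempty and $X$ has a smooth projective model
$\cX$ with SRC fibers over $B\setminus D$. Let $x_b\in X(F_b)$ for $b\in D$.

\emph{Step 1: a pencil of covers.}
Choose an \'etale map from a dense open subset of $X$ to affine space, and use
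weak approximation there. After moving the $x_b$ slightly, they all lie on
one fiber, a finite \'etale subscheme $Z=\Spec F[y]/(P)$ of $X$. We may take
$P$ monic and integral at $D$. Let $\alpha_b\in\fo_b$ be the root
corresponding to $x_b$.

Choose $\alpha\in F$ close to each $\alpha_b$, and a monic $Q\in F[y]$,
divisible by $y-\alpha$, that is close to $P$ at $D$. Then $Q$ is separable.
Put
$$P_\lambda=(1-\lambda)P+\lambda Q,\qquad \Lambda_b=k[\lambda][[z]].$$
Hensel's lemma gives a root $\alpha_b(\lambda)\in\Lambda_b$ of $P_\lambda$
close to $\alpha_b$. It also gives a root $y_b\in\Lambda_b[y]/(P_\lambda)$ of
$P$ close to $y$. Nearby roots are unique, so $\alpha_b(1)=\alpha$, the root
$y_b$ becomes $y$ at $\lambda=0$, and $y_b$ becomes $\alpha_b$ under
$y\mapsto\alpha_b(\lambda)$.

\emph{Step 2: deformation from $\lambda=0$.}
Put $\lambda=t$, and let $\cW$ be the Weil restriction of $X$ from
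$\Gamma[y]/(P_t)$ to $\Gamma$. It extends to a smooth projective family over
a neighborhood of $B\setminus D'$ in $B_R$, for a finite $D'\supset D$. The
fiber $\cW_F$ is geometrically a power of $X$, hence SRC.

For $b\in D$, the root $y_b$ and the inclusion $Z\subset X$ define
$a_b\in\cW(\Gamma_b)$. For $b\in D'\setminus D$, let $a_b$ be the diagonal
image of any point of $X(F_b)$. At $D$, the reductions modulo $t$ come from
the global point $Z\to X$. At a place of $Z$ over $D'\setminus D$, any two
local points of $X$ are joined by a rational curve over the local field: join
their reductions by a very free curve, and lift it by Hensel's lemma. So
Corollary~\ref{coro:R}, applied to each component of $Z$, shows that
$(a_b\bmod t)_{b\in D'}$ is attainable.

Fix $N$. Proposition~\ref{prop:local} gives a point
$$\sigma\in X\bigl(K(B)[y]/(P_\lambda)\bigr)$$
whose value at $y=\alpha_b(\lambda)$ is $N$-close to $x_b$, for each $b\in D$.

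\emph{Step 3: specialization to $\lambda=1$.}
Specializing constants, we get such a $\sigma$ over a finite extension of
$k(\lambda)$. Complete this field at a place over $\lambda=1$, and call the
completion $K=k((t))$ again. Now $\lambda\in1+tR$.

The ring $\Gamma[y]/(P_\lambda)$ is \'etale over $\Gamma$, so $\sigma$ extends
over it by properness. Substituting $y=\alpha_b(\lambda)\in A_b$ gives points
$a_b\in X(\Gamma_b)$ for $b\in D$. They all reduce to the same point of
$X(F)$, namely the value of $\sigma$ at $t=0$, $y=\alpha$.
Proposition~\ref{prop:local}, applied to $\cX_R$, gives a point of $X(K(B))$
that is $N$-close to every $x_b$. Specialize constants once more.
\end{proof}

\section{Simple connectivity}

\begin{theo}\label{theo:bound}
In a flexible orbifold $\fX$ with no nontrivial connected finite \'etale
cover, every type bounds.
\end{theo}

Fix $x\in\fX(k)$ and write $T=T_{\fX}$. Let $\cP$ be the stack of one-pointed
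stable maps $f:(C,0)\to\fX$ of genus zero without stacky points, together
with an isomorphism $f(0)\simeq x$, such that $H^1(C,f^*T(-0))=0$. It is
smooth over the stack of pointed nodal curves. So for each component
$N\subset\cP$, the general member is irreducible and the universal curve
$\cC_N$ is smooth and irreducible. Let $W_N\subset\cC_N$ be the open locus,
away from the nodes and the marking, where evaluation $\cC_N\to\fX$ is smooth.

Given two or more members of $\cP$, attach them at their markings to a
contracted $\bP^1$ carrying a new marking. This is again a member of $\cP$,
which we call a \emph{bouquet}. It is \emph{spanning} if the tangent vectors
$v_i$ of the attached curves span $T_x$. Smoothing the $i$th node moves the
contracted component, to first order, by $v_i$ times a function with a simple
pole at that node and a zero at the marking. Hence the non-special points on
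the contracted component of a spanning bouquet lie in $W_N$.

The next lemma adapts an argument of Koll\'ar \cite{Ko2}; compare
\cite[Section 3]{TX}.

\begin{lemm}\label{lemm:irred}
Under the hypotheses of Theorem~\ref{theo:bound}, there is a component $N$
containing a spanning bouquet, such that $W_N\to\fX$ has geometrically
irreducible generic fiber.
\end{lemm}

\begin{proof}
When $W_N\ne\emptyset$, let $Y_N$ be the normalization of $\fX$ in $\cC_N$. It
is finite and generically \'etale over $\fX$, and its degree counts the
geometric components of the generic fiber. Choose $N$ minimizing this degree,
and write $Y=Y_N$.

Form bouquets from a variable member of $N$ and some fixed members of $\cP$.
They lie in a single component $N'$. The map $\cC_N\to\cC_{N'}$ induces
$Y\to Y_{N'}$, which is an isomorphism by minimality. In particular, we may
assume that $N$ contains a spanning bouquet.

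The markings of the members of $N$ lift to a single point $y_0$ in the finite
fiber of $Y$ over $x$. This point is in the image of $W_N$, so $Y\to\fX$ has
an \'etale local section through it. Since $Y$ is normal, it is \'etale at
$y_0$. The preceding paragraph shows that \emph{every} member of $\cP$ lifts
to $Y$ with marking at $y_0$. For an irreducible member this lift is unique.

Apply this to chains $f\cup g$, where $f\in N$ is irreducible and $g$ is a
very free curve attached to $f$ at $g(0)$. The lifts of the curves $f$ cover a
dense open subset of $Y$. So there is a dense open $\fX^0\subset\fX$, over
which $Y$ is \'etale, with the following property: each very free $g$ with
$g(0)\in\fX^0$ lifts through every point of $Y$ over $g(0)$.

Suppose that $Y\to\fX$ is not \'etale. By purity it is branched along a
divisor. Choose a very free $g$ that meets this divisor and has
$g(0)\in\fX^0$. Replace $g$ by its generic deformation, over the separable
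closure of the function field of the parameter space. Evaluation on the
universal deformation is smooth, so $Y\times_{\fX,g}\bP^1$ is normal. It is
also a union of sections, and thus a disjoint union of sections. This is
impossible, as $g$ still meets the branch divisor. Hence $Y$ is \'etale over
$\fX$, and has degree one.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:bound}]
Let $\xi$ be a type of order $n>1$ at $x$, and take $N$ as in
Lemma~\ref{lemm:irred}.

\emph{Step 1: a family of genus one curves.}
The stack $\Omega=W_N\times_{\fX}W_N$ is irreducible. A point of $\Omega$ gives
two trees, which we glue at their markings and at the two chosen points. The
result is a stable map $f:C\to\fX$ of genus one. Let $\cK$ be the proper stack
of unmarked twisted stable maps of this genus and degree.

We claim that $\cK$ is smooth at $f$. The obstruction space is the cokernel of
$$\operatorname{Ext}^1(\Omega^1_C,\cO_C)\to H^1(C,f^*T).$$
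As $H^1(f^*T(-0))$ vanishes on both trees, $H^1(C,f^*T)$ is a quotient of the
fiber of $f^*T$ at the second gluing point. Any vector $v$ in this fiber is
the displacement of that point under a first-order deformation of the first
tree within $W_N$. Up to sign, the class of $v$ is the obstruction to
extending $f$ over the resulting deformation of $C$. So the cokernel is zero.

Let $\cM$ be the unique irreducible component of $\cK$ meeting the image of
$\Omega$.

\emph{Step 2: cyclic covers.}
Let $f_1,\dots,f_{2r}$ be the curves attached in our spanning bouquet, each
listed twice. For $m\in\{1,n\}$, let $\cT_m$ parametrize smooth genus one
curves $E$ with a connected $\mu_m$-torsor $\tilde E\to E$ and $2r$ points of
$\tilde E$ having distinct images. The modular curve $Y_1(m)$ is irreducible
when $m$ is invertible in $k$ \cite{KM}, so $\cT_m$ is irreducible. Take the
map $E\to B\mu_m\to B\mu_n\stackrel{\xi}{\to}\fX$, and attach the $f_i$ at the
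given points. This defines $\cT_m\to\cK$.

The closure of the image also contains the combs built in the same way from a
connected torsor over a twisted nodal curve of genus one. Indeed, such a curve
can be smoothed, and the torsor deforms with it and stays connected. We use
two kinds of these combs.
\begin{enumerate}
\item[(a)] The handle is a cycle of two lines. The torsor is trivial on each
line, and is glued by the identity at one node and by a generator of $\mu_m$
at the other.
\item[(b)] The handle is $[E_0/\mu_n]$ with the torsor $E_0$, where
$E_0=\bP^1/(0\sim\infty)$ and $\mu_n$ acts by scaling. The branches at its node
have types $\xi$ and $\xi^{-1}$.
\end{enumerate}
Two copies of the spanning bouquet, glued by the generator, give a comb of
kind (a) that lies in the image of $\Omega$. Therefore $\cM$ contains the
images of both $\cT_1$ and $\cT_n$, and so it contains the combs of kind (b).

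\emph{Step 3: connectedness.}
Let $j:\cM\to\bP^1$ be the $j$-invariant of the coarse source curve. Let
$\cM^\nu\to J\to\bP^1$ be the Stein factorization on the normalization. By
Step 2, a dense open subset of $\cT_1$ maps to the smooth locus of $\cK$, and
hence to $J$. The fibers of $\cT_1$ over the $j$-line are irreducible, so
$J\to\bP^1$ is generically injective, and therefore bijective. Thus
$j^{-1}(\infty)$ is connected.

\emph{Step 4: following the nodes.}
Each curve in $j^{-1}(\infty)$ contains a unique cycle. Call a node of the
cycle \emph{good} if the types of both of its branches bound. Cutting the
cycle at two nodes gives two twisted curves of genus zero. So by
Lemma~\ref{lemm:tree}(1), if one node is good then all are.

Under specialization, a node of the cycle goes to a node of the cycle, and its
types stay in the same components of $I(\fX)$. By Lemma~\ref{lemm:tree}(2),
having good nodes is a locally constant property on $j^{-1}(\infty)$. It holds
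in case (a), where the nodes have trivial stabilizer. Hence it holds in case
(b), and $\xi$ bounds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:main}]
By Proposition~\ref{prop:tame} and Lemmas~\ref{lemm:cover}(2)
and~\ref{lemm:easy}, it suffices to prove density when $U$ is tame and
geometrically simply connected. Multiplying by $\bP^2$, assume $\dim U\ge2$.

Consider a nonempty basic open set, given by $\cY\to B\setminus D$ and sets
$\Omega_b$. After enlarging $D$, the data of Definition~\ref{defi:tame} extend
over $B\setminus D$. That is, $\cY$ is open and fiberwise dense in a smooth
proper family $\cZ$ of flexible orbifolds, there is an \'etale map $O\to\cZ$
missing only a set of codimension at least two, and $g$ is defined on
$\bP^1\times O_{\cY}$ with $g(\infty,\cdot)$ extending to $O\to\cY$.

The geometric generic fiber of $\cZ$ is simply connected, because it is normal
and contains $U_{\overline F}$ as a dense open subset. So its types bound, by
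Theorem~\ref{theo:bound}. The same holds in every fiber. Indeed, the relative
cyclotomic inertia stack is smooth over $B\setminus D$, so any type is a
specialization of a type in the geometric generic fiber. Now use properness of
twisted stable maps and Lemma~\ref{lemm:tree}(1).

By Lemma~\ref{lemm:cover}(1) and Theorem~\ref{theo:WA}, there is an
$s\in U(F)$ lying in $\Omega_b$ for all $b\in D$. Extend $\cZ$ over $B$ by
gluing in the charts \eqref{eq:chart} centered at $s$, with the variable $t$
omitted. For $M$ large, $\cZ\to B$ is smooth and
$$s\in\cZ(\fo_b)\subset\Omega_b\qquad(b\in D).$$

Since $\cZ$ is proper and tame over $B\setminus D$, the point $s$ extends to a
representable map from an orbicurve with coarse space $B$ and no stacky points
over $D$. Remove the stacky points one at a time by Lemma~\ref{lemm:glue}. We
obtain a section $B\to\cZ$.

By Lemma~\ref{lemm:comb} with $\deg E$ larger than the genus of $B$, there is
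a section $s$ with $H^1(s^*T_{\cZ/B}(-b))=0$ for all $b$. Evaluation on its
universal deformation is then smooth. So after a general deformation, $s$ lies
in $\cY$ outside a finite set $D'\supset D$, and $s(b)$ lies in the image of
$O$ for $b\in D'\setminus D$.

For such $b$, lift the germ of $s$ to $O(\fo_b)$. Then $g$ gives a curve
$g_b:\bP^1_{F_b}\to U$ with $g_b(0)=s$ and $g_b(\infty)\in\cY(\fo_b)$. For
$b\in D$, let $g_b$ be constant with value $s$. By Corollary~\ref{coro:R},
$(g_b(\infty))_{b\in D'}$ is attainable in $\cY|_{B\setminus D'}$. This gives a
rational point in our open set.
\end{proof}

\begin{rema}\label{rema:chow}
If $p=0$, it is enough that $U$ be separated of finite type. Choose a proper
birational $U_1\to U$ with $U_1$ smooth and quasi-projective. It is an
isomorphism outside a subset of $U$ of codimension at least two. Hence general
very free curves lift, the \'etale covers correspond, and $U_1(\bA_F)$ has dense
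image in $U(\bA_F)$. The same holds for each universal cover.
\end{rema}

\begin{proof}[Proof of Corollary~\ref{coro:fib}]
Extend the given jets to points $x_b\in\cY(\fo_b)$, for all $b\notin S$.
Universal covers have points at the places of $S$, by Lemma~\ref{lemm:cover}.
So it suffices to find one universal cover to which all the $x_b$ lift. In
case (1), take $U$ itself.

In case (2), let $U'$ be the universal cover to which the given section lifts,
and fix $b$. Its degree is invertible in $k$, by Lemma~\ref{lemm:cover}(3). By
Abhyankar's lemma and purity, there is a finite Galois extension $L/F_b$ such
that $U'_L$ extends to a finite \'etale cover $\cY'$ of $\cY_{\fo_L}$. The Galois
group acts on the special fiber $\cY'_b$ over $\cY_b$. A point of $\cY(\fo_b)$
lifts to $U'(F_b)$ exactly when its reduction has a fixed preimage. The fixed
locus is finite \'etale over the connected space $\cY_b$, and it is nonempty
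because of the section. So every point lifts.

In case (3), take any universal cover, a torsor under a finite \'etale
$F$-group $G$. Spread it out over $B\setminus D$, with $D\supset S$. As
$S\ne\emptyset$, the group $\pi_1(B\setminus D)$ is free profinite on a set
containing inertia generators at the points of $D\setminus S$. A cocycle can
take arbitrary values on these generators. So the classes of the $x_b$ in
$H^1(F_b,G)$ come from a single class in $H^1(B\setminus D,G)$. Twist by it.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{coro:iff}]
Sufficiency follows from Theorem~\ref{theo:main}. Conversely, density gives a
map $\bP^1\to U$ through any two points, and hence a very free curve by generic
smoothness. If $\pi_1(U)\neq1$, Lemma~\ref{lemm:cover}(3) gives a local point
at $t=0$ with nontrivial monodromy. Approximate it by a rational point that is
integral elsewhere. We obtain a cover of $\bP^1$ with exactly one branch
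point, which is impossible.
\end{proof}

\section{Cubic surfaces and wild quotients}

For a smooth cubic surface over $F$, Corollary~\ref{coro:fib}(1) gives the
conclusion of \cite[Theorem 2]{HT2} whenever the smooth locus of the model
meets every fiber. If the generic fiber is singular, the obstruction can
occur.

\begin{exam}
Let $p=0$. Consider the locally trivial family of cubic surfaces
$$x_1x_2x_3=x_0^3$$
over $\bP^1$, where $x_0,x_1,x_2,x_3$ take values in $\cO,\cO(-1),\cO,\cO(1)$.
The singular points are the three points of type $A_2$ where two of
$x_1,x_2,x_3$ vanish. The smooth locus of every fiber is strongly rationally
connected \cite[Theorem 21]{HT2}.

However, no section stays in the smooth locus. Such a section would be given by
forms of degrees $d,d-1,d,d+1$, with $x_1,x_2,x_3$ pairwise coprime. If
$x_0\ne0$, these three forms are cubes, so $3$ divides both $d-1$ and $d$. If
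$x_0=0$, one of them vanishes identically, and the other two must both have
degree zero. Neither is possible.
\end{exam}

Our last example shows that Corollary~\ref{coro:fib}(2) fails without tameness.

\begin{exam}\label{exam:wild}
Let $p>0$, and let $\ell\ne p$ be an odd prime. Let $\mu_\ell$ act on $\bP^2$
with weights $0,1,2$. The group $G=\mu_\ell^p\rtimes\bZ/p$ acts on
$\bP^1_y\times(\bP^2)^p$, where $\bZ/p$ translates $y$ and permutes the factors.
The free locus $\tilde U$ has complement of codimension at least two, so
$U=\tilde U/G$ is SRC. We modify the product $U\times\bP^1_z$ over $0$ and
$\infty$.

The Weil restriction of $\mathbb G_m^2/\mu_\ell\simeq\mathbb G_m^2$ along
$w=y^p-y$ is an open subset of $U$. It is also an open subset of
$\bA^1_w\times\bA^{2p}_u$, and we take $u=0$ to be its identity section. Over
$z=0$ use this chart, with coordinates $a=zw$ and $u/z^M$ for $M\gg0$. The new
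fiber is $\bA^{2p+1}$. At an integral point the torus coordinates are close to
$1$, so the local $G$-torsor is induced from $y^p-y=a/z$.

Let $\tau$ be the $G$-torsor over $k(z)$ given by
$$y^p-y=1/z,\qquad v_i^\ell=\frac{y-i}{y-i-1}\quad(i\in\bZ/p).$$
It is unramified outside $\{0,\infty\}$. At $0$ it is the local torsor with
$a=1$, and at $\infty$ it is tame and nontrivial. The twist $\tilde U^\tau$ is
tame and geometrically simply connected. Choose a local point of
$\tilde U^\tau$ at $\infty$, and use a chart \eqref{eq:chart} around its image in
$U$. For $M$ large the new fiber is an affine space, and all integral points
have local torsor $\tau$.

We obtain a smooth $\cY\to\bP^1$ with connected fibers. It has a section, by
Theorem~\ref{theo:main} for $\tilde U^\tau$. But no section meets $\cY_0$ at a
point with $a=0$. For such a section the $G$-torsor would be trivial at $0$,
giving a tame cover of $\bP^1$ branched only at $\infty$.
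\end{exam}

\end{document}
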